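\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\title{Prime ends and logarithmic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\CC{\mathbb C}
\def\DD{\mathbb D}
\def\Sy{\mathbb S}
\def\Cyl{\mathcal C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
A conformal map of the unit disc splits the unit circle into four sets, according to Carath\'eodory's classification of prime ends. We determine which partitions arise in this way. In particular, the sets on which a univalent function has no radial limit are exactly the $G_{\delta\sigma}$ sets of logarithmic capacity zero. The maps are obtained by saturating the exceptional set with a starlike function and then folding its image.
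\end{abstract}

\maketitle

\section{Introduction}

Three known theorems on the boundary behaviour of holomorphic functions in the unit disc $\DD$ lie behind this work.

\smallskip
\noindent{$\blacktriangleright$ \bf Radial limits of univalent functions.} For $f$ holomorphic in $\DD$, let $E(f)$ be the set of points $\zeta$ of the unit circle $\TT$ such that $f(r\zeta)$ has no limit in the Riemann sphere as $r\to1$. Univalence forces this set to be very small, as Beurling showed in \cite{Beu} (see also \cite[Theorem 9.19]{Pom}).

\begin{thma}
If $f$ is univalent in $\DD$, then $E(f)$ has logarithmic capacity zero.
\end{thma}

\smallskip
\noindent{$\blacktriangleright$ \bf The four kinds of prime ends.} Let $f$ be univalent and $\zeta\in\TT$. Write $I(f,\zeta)$ for the set of limit points of $f(z)$ as $z\to\zeta$, and $\Pi(f,\zeta)$ for the set of limit points of $f(r\zeta)$ as $r\to1$. These two continua are the impression and the set of principal points of the prime end of $f(\DD)$ attached to $\zeta$. Carath\'eodory's classification \cite{Car} gives the partition
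\begin{eqnarray*}
U_1(f)&=&\{\zeta\in\TT;\ I(f,\zeta)\textrm{ is a point}\}\\
U_2(f)&=&\{\zeta\in\TT;\ \Pi(f,\zeta)\textrm{ is a point and }\Pi(f,\zeta)\ne I(f,\zeta)\}\\
U_3(f)&=&\{\zeta\in\TT;\ \Pi(f,\zeta)\textrm{ is not a point and }\Pi(f,\zeta)=I(f,\zeta)\}\\
U_4(f)&=&\{\zeta\in\TT;\ \Pi(f,\zeta)\textrm{ is not a point and }\Pi(f,\zeta)\ne I(f,\zeta)\}.
\end{eqnarray*}
Thus $E(f)=U_3(f)\cup U_4(f)$. A second restriction comes from Collingwood's maximality theorem (\cite{Col}, see also \cite[Section 2.6]{Pom}).

\begin{thmb}
If $f$ is univalent in $\DD$, then $U_1(f)\cup U_3(f)$ is residual in $\TT$.
\end{thmb}

\smallskip
\noindent{$\blacktriangleright$ \bf Radial limits of bounded functions.} Without univalence, Fatou's theorem has an exact converse. After partial results of Lohwater and Piranian \cite{LP}, it was obtained by Kolesnikov \cite{Kol}.

\begin{thmc}
A subset of $\TT$ is equal to $E(f)$ for some bounded holomorphic function $f$ if and only if it is a $G_{\delta\sigma}$ set of measure zero.
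\end{thmc}

\smallskip
\noindent$\blacktriangleright$ Theorem C is a complete description, whereas Theorems A and B are only constraints. Which partitions of $\TT$ are produced by univalent functions? Questions on the distribution of prime ends go back to Carath\'eodory's memoir. Frankl \cite{Fra} found a domain having only prime ends of the second and third kinds. Piranian \cite{Pir} studied the problem up to a homeomorphism of the circle, and solved it for domains having only prime ends of the first two kinds; see \cite[Chapter 9]{CL} for the classical theory. As far as we know, no description involving all four kinds has been given, either exactly or up to a homeomorphism. Even the description of $U_3(f)\cup U_4(f)$, that is the univalent counterpart of Theorem C, is the fourth of the open problems listed by Karagulyan in \cite{Kar}.

Our main result answers the question in its exact form.

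\begin{theorem}\label{thm:main}
Consider the following conditions on a partition $(U_1,U_2,U_3,U_4)$ of $\TT$, whose members may be empty:
\begin{itemize}
\item[(a)] $U_1$ is a $G_\delta$ set;
\item[(b)] $U_1\cup U_3$ is a dense $G_\delta$ set;
\item[(c)] $U_3\cup U_4$ is a $G_{\delta\sigma}$ set of logarithmic capacity zero.
\end{itemize}
Then:
\begin{itemize}
\item[(i)] For all univalent functions $f$ in $\DD$, the sets $U_i(f)$ satisfy {\rm(a)}, {\rm(b)} and {\rm(c)}.
\item[(ii)] For all partitions satisfying {\rm(a)}, {\rm(b)} and {\rm(c)}, there exists a bounded univalent function $f$ in $\DD$ such that $U_i(f)=U_i$ for $i=1,2,3,4$.
\end{itemize}
\end{theorem}

Part (i) is classical, and the new statement is (ii). It contains the exact converse of Beurling's theorem.

\begin{theorem}\label{thm:radial}
For $E\subset\TT$, the following are equivalent:
\begin{itemize}
\item[(i)] $E$ is a $G_{\delta\sigma}$ set of logarithmic capacity zero;
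\item[(ii)] $E=E(f)$ for some univalent function $f$;
\item[(iii)] $E$ is the set of points of $\TT$ at which the Taylor series of some bounded univalent function diverges.
\end{itemize}
\end{theorem}

It also settles the topological form of the problem.

\begin{theorem}\label{thm:top}
Let $(U_1,U_2,U_3,U_4)$ be a partition of $\TT$. There exist a univalent function $f$ and a homeomorphism $\chi$ of $\TT$ such that $\chi(U_i(f))=U_i$ for all $i$ if and only if {\rm(a)} and {\rm(b)} hold, $U_3\cup U_4$ is a $G_{\delta\sigma}$ set, and $U_1\cup U_2$ meets every arc in an uncountable set.
\end{theorem}

The first step of the construction resembles the saturation scheme of Bayart and Heurteaux \cite{BH}. They start from an arbitrary small set, attach to each of its coverings a function which is large there, and add these functions inside a positive cone, where no term can cancel another. For Fourier series, where positivity is missing, they recover it in one real coordinate at a time and give their blocks disjoint spectra. Univalent functions cannot be added, but the logarithms of starlike functions depend linearly on a positive measure, and we saturate in that cone. The resulting domain is a comb, with an infinite ray for each point of $U_3\cup U_4$. We then insert blocks into disjoint teeth of the comb. Only the real coordinate carries their oscillation, and the imaginary coordinate keeps them apart.

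Several ingredients are borrowed. Potentials which are infinite on a given polar set go back to Evans and Cartan. Zigzag channels are the traditional source of inaccessible prime ends. The idea of opening slit domains with potentials, and of correcting a quasiconformal model afterwards, appears in Bishop's work on interpolation and welding \cite{Bi06,Bi07}. What has to be added is a rule for folding the comb which controls both cluster sets at every point.

\medskip

Section \ref{sec:gf} states and proves an abstract theorem on combs. Section \ref{sec:univalent} transfers it to the disc and proves Theorem \ref{thm:main}. Theorems \ref{thm:radial} and \ref{thm:top} are deduced in Section \ref{sec:applications}.

\medskip

Let us fix some conventions. Arcs are open and nonempty unless they are said to be closed, and $|J|$ is the length of $J$. The distance to the empty set is $+\infty$. A Borel subset of $\TT$ has capacity zero if and only if it lies in open subsets of $\TT$ of arbitrarily small capacity; we refer to \cite{Pom,Ran} for potential theory. We shall use Lindel\"of's theorem in the following form \cite[Theorem 2.16]{Pom}: if $f$ is univalent, then $\Pi(f,\zeta)$ is contained in the cluster set of $f$ along any path of $\DD$ ending at $\zeta$.

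\section{The general framework}\label{sec:gf}

Let $\Sy=\RR/2\pi\ZZ$ and let $\Cyl=\RR\times\Sy$ be the cylinder, whose points are written $z=x+iy$. We are given a lower semicontinuous function $P:\Sy\to(-\infty,+\infty]$ and a partition $(V_1,V_2,V_3,V_4)$ of $\Sy$. We set
$$\Omega=\{x+iy\in\Cyl;\ x<P(y)\},\qquad Y=\{y\in\Sy;\ P(y)=+\infty\}.$$
The domain $\Omega$ is called the \emph{comb} of $P$.

\begin{definition}\label{def:tends}
A sequence $(z_m)$ of $\Omega$ \emph{tends to} $y\in\Sy$ if $\im z_m\to y$ and $\liminf\re z_m\ge P(y)$. The same terminology applies to paths. Let $H:\Omega\to\Cyl$ be continuous, and bounded on each set $\{\re z\ge c\}$. We denote by $I(y)$ the set of limit points of $H$ along sequences tending to $y$, and by $\Pi(y)$ the set of limit points of $H(x+iy)$ as $x$ increases to $P(y)$.
\end{definition}

The set $I(y)$ is a continuum. Indeed, let $t_k$ increase strictly to $P(y)$, and let $\varepsilon_k$ decrease to $0$ so fast that $P>t_k$ on $[y-\varepsilon_k,y+\varepsilon_k]$. The sets $N_k=\{z\in\Omega;\ \re z>t_k,\ |\im z-y|<\varepsilon_k\}$ are connected and decreasing, and $I(y)=\bigcap_k\overline{H(N_k)}$.

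\begin{theorem}\label{thm:comb}
Assume that
\begin{description}
\item[(C1)] both $Y$ and $\Sy\setminus Y$ are dense;
\item[(C2)] if $t>P(y)$, then $\{P\le t\}$ accumulates at $y$ from both sides;
\item[(C3)] $V_1$ is a $G_\delta$ set, $V_1\cup V_3$ is a dense $G_\delta$ set, and $V_3\cup V_4$ is a $G_{\delta\sigma}$ set contained in $Y$.
\end{description}
Then there is a quasiconformal embedding $H:\Omega\to\Cyl$, equal to the identity on $\{\re z<\min P\}$ and bounded on the rest of $\Omega$, such that
\begin{itemize}
\item[(i)] if $y\in V_1$, then $I(y)$ is a point;
\item[(ii)] if $y\in V_2$, then $\Pi(y)$ is a point and $\Pi(y)\neq I(y)$;
\item[(iii)] if $y\in V_3$, then $\Pi(y)$ is not a point and $\Pi(y)=I(y)$;
\item[(iv)] if $y\in V_4$, then $\Pi(y)$ is not a point and $\Pi(y)\ne I(y)$;
\item[(v)] if $y\in V_3\cup V_4$, then the cluster set of $H$ along any path tending to $y$ contains $\Pi(y)$.
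\end{itemize}
\end{theorem}

Let us explain the strategy. Each selected tooth of the comb is sent forward, brought back near its starting point, and then subdivided. The lengths of the successive excursions above $y$ determine $\Pi(y)$. The excursions of neighbouring teeth determine $I(y)$. The main difficulty is that a long excursion drags along all the thin teeth it contains, which could destroy continuity at points of $V_1$. We therefore release these thin teeth in the middle of the excursion. Assumption {\bf (C2)} ensures that this can be done early enough. Since the folds are then nested infinitely often, each of them has to be almost conformal.

\subsection{Folding a half-strip}

\begin{lemma}\label{lem:fold}
Let $0<\eta\le1/10$, $w>0$, $B=w+w/\eta$, $A\ge B$ and $0<\lambda\le\eta/16$. Let $S=(0,+\infty)\times(-w/2,w/2)$. There exist $0<u<s$, with $s\ge w/(4\lambda)$, and an injective map $h:\overline S\to\overline S$, with $h(S)\subset S$, such that
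\begin{itemize}
\item $h$ is piecewise $\mathcal C^1$ and $(1+\eta)$-Lipschitz, $\partial h\neq0$ and $|\bar\partial h|\le\eta|\partial h|$;
\item $h(z)=z$ if $\re z=0$;
\item $\re h(z)=A$ if $\re z=u$, and $\re h(z)\le A+w$ if $\re z\le s$;
\item $h(z)=B+iw/4+\lambda(z-s)$ if $\re z\ge s$.
\end{itemize}
\end{lemma}

\begin{proof}
We define a $\mathcal C^1$ curve $\gamma:[0,+\infty)\to\CC$ with $\gamma(0)=0$. At first $\gamma'(x)=e^{-\eta x/w}$, until the speed has dropped to $\lambda$. At that moment $\gamma$ is real and smaller than $w/\eta$. From then on, $\gamma$ has constant speed $\lambda$ and describes successively
\begin{itemize}
\item the real axis up to the point $A$, which is reached at time $u$;
\item the right half of the circle with diameter $[A,A+iw/8]$;
\item the segment from $A+iw/8$ back to $B+iw/8$;
\item the left half of the circle with diameter $[B+iw/8,B+iw/4]$, whose end is reached at time $s$;
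\item the half-line $B+iw/4+\RR_+$.
\end{itemize}
The half-circles have total length $\pi w/8$, so that $s\ge w/(4\lambda)$. We have $|\gamma'|\le1$ and, since $16\lambda\le\eta$, $|\gamma''|\le\eta|\gamma'|/w$. Set
$$h(x+iy)=\gamma(x)+iy\gamma'(x).$$
Then $\bar\partial h=iy\gamma''/2$ and $\partial h=\gamma'+iy\gamma''/2$, which gives the first property. The initial part of $\overline S$ is mapped injectively onto a trapezoid lying to the left of the abscissa $w/\eta=B-w$. The rest is mapped onto the normal tube of half-width $\lambda w/2\le w/320$ around the remaining curve. This tube is embedded, because the radii are $w/16$ and the horizontal parts are $w/8$ apart. It lies in $S$ and meets the trapezoid only along their common side. The other properties can be read from the definition.
\end{proof}

\subsection{A tree of teeth}

For $t<P(y)$, let $J_t(y)$ be the component of the open set $\{P>t\}$ which contains $y$. A \emph{tooth} is such a component $J$, given together with its \emph{level} $x_J=t$. Its \emph{lane} is $S_J=(x_J,+\infty)\times J$ and its \emph{entrance} is $\{x_J\}\times J$. We record four facts.
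\begin{description}
\item[(T1)] $J_t(y)$ is the union of the $J_{t'}(y)$, $t<t'<P(y)$. The maximal length of the components of $\{P>t\}$ tends to $0$ as $t\to+\infty$.
\item[(T2)] If $y\in\overline J$, then $x_J\le P(y)$. If moreover $x_J<P(y)$, then $y\in J$.
\item[(T3)] The boundary of $\Omega\cap S_J$ in $\Omega$ is the entrance of $J$.
\item[(T4)] If $y_m\in J_m$, $y_m\to y$ and $|J_m|\to0$, then $\liminf x_{J_m}\ge P(y)$.
\end{description}
The first follows from lower semicontinuity and {\bf (C1)}, and the second from {\bf (C2)}. For the third, note that $P\le x_J$ at the endpoints of $J$. For the last, if $x_{J_m}\le t<P(y)$ and $y_m\in J_t(y)$, then $J_m\supset J_t(y)$.

We next encode the partition. Write $\Sy\setminus V_1=\bigcup_{l\ge1}F_l$, where $(F_l)$ is an increasing sequence of closed sets, and let
$$\rho(y)=\min\{l\ge1;\ y\in F_l\},\qquad\textrm{with }\rho(y)=\infty\textrm{ on }V_1.$$
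Since $Y$ is dense, we can choose a countable set $D_l\subset Y\setminus F_l$ which accumulates at every point of $\partial F_l$ and at no point outside $F_l$. We put
$$F_l^+=F_l\cup D_l,\qquad M_l=(V_3\cap F_l)\cup D_l,$$
and $F_l=F_l^+=\emptyset$ for $l=0$ and $l=\infty$. The set $F_l^+$ is closed and $M_l\subset Y\cap F_l^+$. Moreover
\begin{equation}\label{eq:M}
F_l\subset\overline{M_l}\qquad(1\le l<\infty),
\end{equation}
because $V_1\cup V_3$ is dense and $V_1$ does not meet $F_l$, so that $V_3$ is dense in the interior of $F_l$. Finally, let $G_0=V_1\cup V_3$ and write $V_3\cup V_4=\bigcup_{i\ge1}G_i$, where each $G_i$ is a $G_\delta$ set. For $i\ge0$, choose open sets $\Sy=O_{i,0}\supset O_{i,1}\supset\cdots$ with intersection $G_i$.

We now select a tree of teeth, called \emph{nodes}. A node $J$ carries a \emph{rank} $\rho_J\in\{0,1,\dots,\infty\}$, a real number $s_J>x_J$ and a map $h_J:\overline{S_J}\to\overline{S_J}$. The root has generation $0$. Its arc is $\Sy$, its level is $-\infty$, its lane is $\Cyl$, its rank is $0$ and its map is the identity. We choose its number $s_J$ so that the components of $\{P>s_J\}$ have length at most $10^{-6}$.

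Let $J$ be a node of generation $n$. We assume, as is true for the root, that all the components of $\{P>s_J\}$ have length at most
$$\delta_J=\min\big(10^{-6(n+1)},|J|/100\big).$$

\smallskip
\noindent{\it Step 1: the children.} An arc $J'\subset J$ is \emph{detached} if
$$|J'|\le\min\big(\delta_J,\dist(J',F_{\rho_J}^+)\big).$$
This property passes to subarcs and to increasing unions, and $J$ does not have it. For $y\in J$, let $\tau(y)$ be the least $t\in(x_J,P(y))$ such that $J_t(y)$ is detached or $t=s_J$, when there is such a $t$. The least value exists by {\bf (T1)}. The children of $J$ are the teeth $J_{\tau(y)}(y)$, with level $\tau(y)$.

The function $\tau$ is constant on each child, so that the arcs of the children are pairwise disjoint. They have length at most $\delta_J$, and their levels belong to $(x_J,s_J]$ and are at least $\min P$. Every $y\in J$ with $P(y)>s_J$ belongs to a child. A child whose closure meets $F_{\rho_J}^+$ is not detached, hence has level $s_J$.

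\smallskip
\noindent{\it Step 2: rank and range.} A child $J'$ is an \emph{heir} of $J$ if
$$\overline J\cap F_{\rho_J}\ne\emptyset\quad\textrm{and}\quad\overline{J'}\cap F_{\rho_J}^+\ne\emptyset.$$
Heirs have level $s_J$, and the root has none. For an heir we set $\rho_{J'}=\rho_J$. For any other child, $\rho_{J'}$ is the least $l>\rho_J$ such that $\overline{J'}$ meets $F_l^+$, or $\infty$ if there is no such $l$. We then define
$$r_{J'}=10^{-\rho_{J'}}+|J'|^{1/2},\qquad
b_{J'}=\left\{\begin{array}{ll}b_J/\lambda_J&\textrm{if $J'$ is an heir}\\ r_{J'}&\textrm{otherwise,}\end{array}\right.$$
where $\lambda_J\in(0,1)$ is the number attached to $J$ in Step 4. By induction, $b_{J'}\ge|J'|^{1/2}$.

\smallskip
\noindent{\it Step 3: the amplitude.} For a node $L$ of generation $m$, let $\kappa_i(L)$ be the largest $k\le m$ such that $L\subset O_{i,k}$. If $\overline{J'}\cap F_{\rho_{J'}}=\emptyset$, we set $a_{J'}=1$. Otherwise we set $a_{J'}=2^{-i}$, where $i$ is the least integer in $[0,n]$ such that $\kappa_i(J')>\kappa_i(J)$, and $i=n+1$ if there is none.

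\smallskip
\noindent{\it Step 4: the fold.} Let $\eta=10^{-(n+1)}$, $w=|J'|\le\eta^6$ and $A=a_{J'}b_{J'}$. The number $B_{J'}=w+w/\eta$ satisfies
\begin{equation}\label{eq:B}
B_{J'}\le2\eta^2w^{1/2}\le\min(A,r_{J'}/50).
\end{equation}
We apply Lemma \ref{lem:fold}, translated to the lane of $J'$. This gives the map $h_{J'}$ and two levels $x_{J'}<u_{J'}<s_{J'}$. We take the parameter $\lambda=\lambda_{J'}$ so small that $s_{J'}\ge x_{J'}+1$ and that the components of $\{P>s_{J'}\}$ have length at most $\delta_{J'}$. This completes the induction.

\subsection{The embedding}

For $n\ge1$, let $\Theta_n:\Cyl\to\Cyl$ be equal to $h_J$ on the lane of each node $J$ of generation $n$, and to the identity elsewhere. This map is injective. For a node $J$ of generation $n$, with ancestors $J_1,\dots,J_n=J$ after the root, we write
$$g_J=h_{J_1}\circ\cdots\circ h_{J_n}.$$
For the root, $g_J$ is the identity. Since $\prod_n(1+10^{-n})<2$, the map $g_J$ is injective and $2$-Lipschitz on $\overline{S_J}$.

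\begin{lemma}\label{lem:H}
For each $n\ge1$, the sequence $(\Theta_n\circ\cdots\circ\Theta_m)_{m\ge n}$ is locally stationary on $\Omega$. Let $H_n$ be its limit. Then $H=H_1$ is a quasiconformal, locally $2$-Lipschitz embedding of $\Omega$. If $J$ is a node of generation $n$, then
\begin{equation}\label{eq:factor}
H=g_J\circ H_{n+1}\quad\textrm{on }\Omega\cap S_J.
\end{equation}
\end{lemma}

\begin{proof}
Every point of $\Omega$ lies in an open rectangle $(x',x'')\times K$ with $P>x''$ on $K$. If the lane of a node $J$ meets this rectangle, then $J\supset K$. This happens for at most one node in each generation, and for finitely many generations. The first assertion follows, and so does the injectivity of $H$.

Let $\Omega_n$ be the union of $\Omega$ and of the lanes of generation $n$. These open sets decrease, and $\Theta_n(\Omega_n)\subset\Omega_n$. The lanes of generation $n$ form a locally finite family in $\Omega_n$. Their boundaries in $\Omega_n$ are their entrances, on which the folds are the identity. Thus $\Theta_n$ is locally $(1+10^{-n})$-Lipschitz on $\Omega_n$, and it is quasiconformal there with constant $(1+10^{-n})/(1-10^{-n})$. The product of these constants converges, so that $H$ is quasiconformal. Formula \eqref{eq:factor} holds because each fold maps its lane into itself.
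\end{proof}

\begin{lemma}\label{lem:size}
Let $J$ be a node of generation $n\ge1$. Then
$$H_n(\Omega\cap S_J)\subset(x_J,x_J+b_J+r_J]\times J.$$
\end{lemma}

\begin{proof}
Only the upper bound for the real part needs a proof. Let $z\in\Omega\cap S_J$. We argue by induction on the number of descendants of $J$ whose lane contains $z$. Recall that $\re h_J\le x_J+b_J+|J|$ up to the level $s_J$, and that $|J|\le r_J/1000$.

If $z$ lies in the lane of no child, then $\re z\le s_J$ and $H_n(z)=h_J(z)$, which gives the bound. Otherwise, let $J'$ be the child with $z\in S_{J'}$, so that $H_n(z)=h_J(H_{n+1}(z))$.

If $J'$ is not an heir, then $b_{J'}=r_{J'}\le r_J/10$. By induction, $H_{n+1}(z)$ is within $r_J/5$ of the entrance of $J'$, whose level is at most $s_J$. As $h_J$ is $2$-Lipschitz,
$$\re H_n(z)\le x_J+b_J+|J|+2r_J/5.$$
If $J'$ is an heir, then $x_{J'}=s_J$ and $r_{J'}\le r_J$. The last property of Lemma \ref{lem:fold} gives
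$$\re H_n(z)\le x_J+B_J+\lambda_J(b_{J'}+r_{J'})\le x_J+b_J+B_J+\lambda_Jr_J,$$
and we conclude by \eqref{eq:B}.
\end{proof}

The nodes of the first generation satisfy $b_J=r_J\le1$, and their levels are bounded. Hence $H$ is the identity on $\{\re z<\min P\}$ and is bounded on the rest of $\Omega$.

A \emph{branch} is an infinite sequence $(J_n)_{n\ge0}$ of nodes, starting at the root, each being a child of the previous one. Every point of $Y$ belongs to all the nodes of some branch.

\begin{lemma}\label{lem:rank}
If $J$ is a node and $y\in\overline J$, then $\rho_J\le\rho(y)$. If $(J_n)$ is a branch and $y\in\overline{J_n}$ for all $n$, then $\rho_{J_n}\to\rho(y)$. If in addition $y\notin V_1$, then $J_{n+1}$ is an heir of $J_n$ for all large $n$, and $P(y)=+\infty$.
\end{lemma}

\begin{proof}
Suppose that $l=\rho(y)$ is finite, and let $J'$ be a child of $J$ with $y\in\overline{J'}$. If $\rho_J<l$, then $\rho_{J'}\le l$ because $y\in F_l^+$. If $\rho_J=l$, then $J'$ is an heir. This proves the first assertion by induction, and shows that once a branch above $y$ reaches the rank $l$, it consists of heirs.

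Ranks do not decrease along a branch. For $k<\rho(y)$, the set $\overline{J_n}$ is disjoint from $F_k$ for large $n$, so that the rank cannot remain equal to $k$. Hence $\rho_{J_n}\to\rho(y)$. Finally, levels increase by at least $1$ from a node to an heir, and {\bf (T2)} gives $P(y)=+\infty$.
\end{proof}

Along a succession of heirs, the folds act as similarities. More precisely, let $J_N,\dots,J_n$ be nodes of generations $N,\dots,n$, with $N\geq1$, each being an heir of the previous one. Let $\omega_n=h_{J_N}\circ\cdots\circ h_{J_{n-1}}$ and $\Lambda_n=\lambda_{J_N}\cdots\lambda_{J_{n-1}}$, with $\omega_N$ the identity and $\Lambda_N=1$. Then
\begin{equation}\label{eq:heirs}
\omega_n(z)=\Lambda_nz+c_n\ \textrm{ on }\overline{S_{J_n}},\qquad\Lambda_nb_{J_n}=b_{J_N},\qquad H_N=\omega_n\circ H_n\ \textrm{ on }\Omega\cap S_{J_n},
\end{equation}
for some constant $c_n$. The next lemma says that the points of $M_l$ always use the whole range.

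\begin{lemma}\label{lem:far}
Let $J$ be a node of generation $N\ge1$ and of finite rank $l$, and let $y\in J\cap M_l$. There exists $x>x_J$ such that $\re H_N(x+iy)\ge x_J+b_J$.
\end{lemma}

\begin{proof}
Let $(J_n)$ be the branch of the nodes containing $y$, so that $J_N=J$. Since $y\in F_l^+$, this branch proceeds from $J_N$ by heirs as long as $\overline{J_n}$ meets $F_l$. If this fails at some time, the first node for which it fails has amplitude $1$. Otherwise $y\in F_l$, hence $y\in V_3\subset G_0$. Then $\kappa_0(J_n)\to+\infty$, and $a_{J_n}=1$ infinitely often.

In both cases we reach by heirs a node $J_n$ of rank $l$ and amplitude $1$. Its child containing $y$ has level $s_{J_n}$, so that $z=u_{J_n}+iy$ lies in the lane of no child of $J_n$. Therefore $\re H_n(z)=\re h_{J_n}(z)=x_{J_n}+b_{J_n}$. Since $\omega_n$ maps $\overline{S_{J_n}}$ into $\overline{S_J}$, the result follows from \eqref{eq:heirs}.
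\end{proof}

\subsection{Proof of Theorem \ref{thm:comb}}

We fix $y\in\Sy$ and distinguish three cases.

\smallskip
\noindent{\it Case 1: $y\notin V_1$ and $P(y)=+\infty$.} Let $l=\rho(y)$ and let $(J_n)$ be the branch of the nodes containing $y$. By Lemma \ref{lem:rank}, there is $N\ge1$ such that, for $n\ge N$, the node $J_n$ has rank $l$ and $J_{n+1}$ is its heir. A sequence tends to $y$ if and only if it eventually enters each lane $S_{J_n}$ and stays there. By \eqref{eq:factor}, we may compute all the cluster sets with $H_N$ instead of $H$, since $g_{J_{N-1}}$ is continuous and injective on a closed lane.

We use \eqref{eq:heirs} and write $b=b_{J_N}$. The half-strips $\omega_n(\overline{S_{J_n}})$ are nested, and their widths tend to $0$. Let $\xi_n$ be the abscissa of the left side of the $n$-th one. Then $\xi_{n+1}-\xi_n=\Lambda_nB_{J_n}\in[0,\Lambda_n]$, and $\Lambda_n$ decreases geometrically. These left sides therefore converge to a point $q$.

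Lemma \ref{lem:size} and $\Lambda_nr_{J_n}\to0$ show that $I(y)\subset[q,q+b]$. By \eqref{eq:M}, each $J_n$ meets $M_l$. Lemma \ref{lem:far} then gives $z_n\in\Omega\cap S_{J_n}$ with $\re H_N(z_n)\ge\xi_n+b$. Thus
\begin{equation}\label{eq:I}
q+b\in I(y)\subset[q,q+b].
\end{equation}

Let $a=\limsup a_{J_n}$. If $x_{J_n}<x\le x_{J_{n+1}}$, then $H_n(x+iy)=h_{J_n}(x+iy)$, so that
$$\xi_n\le\re H_N(x+iy)\le\xi_n+a_{J_n}b+\Lambda_n.$$
Hence $\Pi(y)\subset[q,q+ab]$.

Consider now any path tending to $y$. By {\bf (T3)}, for all large $n$ it meets the entrance of $J_n$ and the segment $\Gamma_n=\{u_{J_n}\}\times J_{u_{J_n}}(y)$, at times which tend to the end of the path. The segment $\Gamma_n$ meets the lane of no child of $J_n$: such a child would contain $y$ and have a level smaller than $s_{J_n}$. So $H_n=h_{J_n}$ on $\Gamma_n$, and $\re H_N=\xi_n+a_{J_n}b$ on $\Gamma_n$. The cluster set along the path therefore contains $q$ and $q+ab$. Being a connected subset of $[q,q+b]$, it contains $[q,q+ab]$. This applies in particular to the horizontal ray. We have proved that
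\begin{equation}\label{eq:Pi}
\Pi(y)=[q,q+ab],
\end{equation}
and that (v) holds.

It remains to compute $a$. For $n\ge N$, the set $\overline{J_n}$ meets $F_l$, so that $a_{J_n}$ is given by the second rule of Step 3. For each $i$, the sequence $(\kappa_i(J_n))_n$ is nondecreasing, and it is unbounded exactly when $y\in G_i$. Consequently $a=2^{-i}$, where $i$ is the least index such that $y\in G_i$, and $a=0$ if there is none. This means that $a=1$ if $y\in V_3$, that $0<a\le1/2$ if $y\in V_4$, and that $a=0$ if $y\in V_2$. Together with \eqref{eq:I} and \eqref{eq:Pi}, this gives (ii), (iii) and (iv) in the present case.

\smallskip
\noindent{\it Case 2: $y\notin V_1$ and $P(y)<+\infty$.} By {\bf (C3)}, $y\in V_2$. The map $x\mapsto H(x+iy)$ is Lipschitz, so that $\Pi(y)$ is a point. We must find two distinct points in $I(y)$.

Let $l=\rho(y)$ and use \eqref{eq:M} to choose $y_m\in M_l$ with $y_m\to y$. Starting from the root, we pass to a child and to a subsequence whenever a child contains infinitely many $y_m$. This process stops, by the last assertion of Lemma \ref{lem:rank}. We obtain a node $J$, of generation $n$, which contains all the $y_m$ and whose children contain only finitely many of them each. Since $y_m\in Y$, it belongs to a child $J_m$. The children being disjoint, $|J_m|\to0$.

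We have $y\in\overline J$, hence $\rho_J\le l$. If $\rho_J=l$, then $J_m$ is an heir and $b_{J_m}=b_J/\lambda_J$. If $\rho_J<l$, observe that $y\notin F_k^+$ for $k<l$, because $y\notin Y$. For large $m$, the set $\overline{J_m}$ misses these sets and meets $F_l^+$. So $J_m$ is not an heir, it has rank $l$, and $10^{-l}\le b_{J_m}\le1$. In both situations, $J_m$ has rank $l$ and $b_{J_m}$ stays between two positive constants.

Let $z_m=x_{J_m}+iy_m$, so that $H_{n+1}(z_m)=z_m$. Lemma \ref{lem:far} gives a point $z_m'$, further on the same horizontal line, with $\re H_{n+1}(z_m')\ge x_{J_m}+b_{J_m}$. By {\bf (T4)}, both $(z_m)$ and $(z_m')$ tend to $y$. By Lemma \ref{lem:size}, their images under $H_{n+1}$ remain in a compact subset of $\overline{S_J}$, and they stay a positive distance apart. Since $g_J$ is continuous and injective, \eqref{eq:factor} shows that $I(y)$ is not a point.

\smallskip
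\noindent{\it Case 3: $y\in V_1$.} Suppose first that there is a branch $(J_n)$ with $y\in\overline{J_n}$ for all $n$. The levels increase strictly, so that {\bf (T2)} gives $x_{J_n}<P(y)$ and $y\in J_n$. Every sequence tending to $y$ thus lies eventually in each $S_{J_n}$. By Lemma \ref{lem:rank}, $\rho_{J_n}\to\infty$. Hence $r_{J_n}\to0$, and infinitely many $J_n$ are not heirs. For these, $b_{J_n}=r_{J_n}$, and Lemma \ref{lem:size} shows that $H(\Omega\cap S_{J_n})$ has diameter at most $2(2r_{J_n}+|J_n|)$. Therefore $I(y)$ is a point.

Suppose now that there is no such branch. Then $y\notin Y$, so that $y$ belongs to none of the closed sets $F_l^+$. Let $(z_m)$ tend to $y$ and write $y_m=\im z_m$. As in Case 2, after extracting a subsequence we find a node $J$, of generation $n$, such that $S_J$ contains all the $z_m$ while the lane of each child contains only finitely many of them. If $z_m$ lies in the lane of a child $J_m$, let $z_m^*=x_{J_m}+iy_m$. Otherwise let $z_m^*=z_m$.

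The children $J_m$ which occur shrink to $y$. For large $m$ they are not heirs, and their ranks tend to $\infty$. Thus $b_{J_m}=r_{J_m}\to0$, and Lemma \ref{lem:size} yields
\begin{equation}\label{eq:star}
|H_{n+1}(z_m)-z_m^*|\to0.
\end{equation}
We claim that $z_m^*\to P(y)+iy$. We have $\liminf\re z_m^*\ge P(y)$ by Definition \ref{def:tends} and {\bf (T4)}. Let $t>P(y)$, and note that $t>x_J$ by {\bf (T2)}. If $P(y_m)\le t$, then $\re z_m^*\le t$. For the other indices, {\bf (C2)} shows that the arcs $J_t(y_m)$ shrink to $y$. Since $y\notin F_{\rho_J}^+$, they are detached for large $m$. Then $\tau(y_m)\le t$, and again $\re z_m^*\le t$. This proves the claim.

By \eqref{eq:factor} and \eqref{eq:star}, $H(z_m)\to g_J(P(y)+iy)$. There are only countably many nodes, so that $I(y)$ is at most countable. Being a continuum, it is a point. \qed

\section{Univalent functions}\label{sec:univalent}

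\subsection{A saturating measure}

For a probability measure $\mu$ on $\TT$, we write
$$p_\mu(z)=\int\log\frac1{|t-z|}\,d\mu(t).$$
This function is lower semicontinuous and at least $-\log2$ on $\overline\DD$, and it is integrable on $\TT$. We denote by $\sigma_A$ the normalized length on an arc $A$.

\begin{lemma}\label{lem:average}
If the arc $A$ has $\zeta$ as an endpoint and $|A|\to0$, then $\int p_\mu\,d\sigma_A\to p_\mu(\zeta)$.
\end{lemma}

\begin{proof}
If $p_\mu(\zeta)=+\infty$, this is lower semicontinuity. Otherwise $\mu(\{\zeta\})=0$. We have $\int p_\mu\,d\sigma_A=\int p_{\sigma_A}\,d\mu$, and $p_{\sigma_A}(t)\to\log(1/|t-\zeta|)$ for $t\ne\zeta$. Moreover
$$-\log2\le p_{\sigma_A}(t)\le\log\frac1{|t-\zeta|}+C,$$
as one sees by separating the cases $|t-\zeta|\ge2|A|$ and $|t-\zeta|<2|A|$. Dominated convergence applies.
\end{proof}

The following lemma is classical. We include a proof because we need a measure without atoms and carried by the circle.

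\begin{lemma}\label{lem:measure}
Let $E\subset\TT$ be a Borel set of capacity zero. There is a probability measure $\mu$ on $\TT$, without atoms and with full support, such that $p_\mu=+\infty$ on $E$ and on a dense subset of $\TT$.
\end{lemma}

\begin{proof}
We first saturate a nonempty open set $O\subset\TT$. Let $v=\log(1/\capa O)$. Choose an increasing sequence $(K_m)$ of finite unions of closed arcs contained in $O$, whose interiors cover $O$. Let $\nu_m$ be the equilibrium measure of $K_m$ and let $v_m=\log(1/\capa K_m)$, so that $v_m\to v$. By Frostman's theorem \cite[Theorem 3.3.4]{Ran}, $p_{\nu_m}\le v_m$ everywhere, with equality almost everywhere on $K_m$. Let $\nu$ be a weak-$*$ limit point of $(\nu_m)$. Since $p_{\sigma_A}$ is continuous, we get $\int p_\nu\,d\sigma_A\le v$ for every arc $A$, with equality if $\overline A\subset O$. By Lemma \ref{lem:average}, $p_\nu\le v$ on $\TT$ and $p_\nu=v$ on $O$. In particular $\nu$ has no atom.

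Now add a countable dense set to $E$, which keeps the capacity equal to zero. For $k\ge2$, choose an open set containing $E$ for which $v\ge4^k$, and let $\mu_k$ be the measure just constructed. Then $\mu=\frac12\sigma_\TT+\sum_{k\ge2}2^{-k}\mu_k$ is suitable.
\end{proof}

\subsection{From the disc to a comb}

Let $\mu$ be given by Lemma \ref{lem:measure}, and set
$$\varphi(z)=z\exp\left(2\int\log\frac1{1-\bar tz}\,d\mu(t)\right),\qquad z\in\DD.$$

\begin{lemma}\label{lem:starlike}
There is a homeomorphism $\beta:\TT\to\Sy$ with the following properties.
\begin{itemize}
\item The function $P=2p_\mu\circ\beta^{-1}$ is lower semicontinuous and satisfies {\bf (C1)} and {\bf (C2)}.
\item The map $L=\log\varphi$ is a conformal bijection from $\DD\setminus\{0\}$ onto the comb $\Omega$ of $P$.
\item A sequence $(z_m)$ of $\DD\setminus\{0\}$ converges to $\zeta\in\TT$ if and only if $(L(z_m))$ tends to $\beta(\zeta)$.
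\end{itemize}
\end{lemma}

\begin{proof}
The function $\re(z\varphi'(z)/\varphi(z))$ is the Poisson integral of $\mu$, hence is positive. So $\varphi$ is univalent and its image is starlike with respect to $0$. Since $\mu$ has no atom, dominated convergence shows that
$$\im L(z)=\arg z-2\int\arg(1-\bar tz)\,d\mu(t)$$
extends continuously to $\overline\DD\setminus\{0\}$, with values in $\Sy$. Let $\beta$ be its restriction to $\TT$. The derivative of $\im L(re^{i\theta})$ with respect to $\theta$ is the Poisson integral of $\mu$. Therefore $\beta$ increases by $2\pi\mu(A)$ along each arc $A$, and it is a homeomorphism because $\mu$ has full support. Property {\bf (C1)} follows from Lemma \ref{lem:measure} and the integrability of $p_\mu$. Property {\bf (C2)} follows from Lemma \ref{lem:average}.

We have $\re L(z)=\log|z|+2p_\mu(z)$. The inequality $|t-r\zeta|^2\ge r|t-\zeta|^2$ and lower semicontinuity give $p_\mu(r\zeta)\to p_\mu(\zeta)$ as $r\to1$. The ray of argument $y$ meets $\varphi(\DD)$ along a segment $[0,R)e^{iy}$, where $R\le+\infty$. The preimage of this segment leaves every compact subset of $\DD$, and $\im L=y$ on it. It must therefore end at $\zeta=\beta^{-1}(y)$. By Lindel\"of's theorem, $|\varphi(r\zeta)|\to R$, so that $\log R=P(y)$. This proves the second assertion.

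If $z_m\to\zeta$, then $(L(z_m))$ tends to $\beta(\zeta)$, by the continuity of $\im L$ and the lower semicontinuity of $p_\mu$. Conversely, if $(L(z_m))$ tends to $\beta(\zeta)$, then $(z_m)$ has no limit point in $\DD$. Each of its limit points $\zeta'\in\TT$ satisfies $\beta(\zeta')=\beta(\zeta)$, so that $z_m\to\zeta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We begin with (ii). Apply Lemma \ref{lem:measure} to $E=U_3\cup U_4$, then Lemma \ref{lem:starlike}, and set $V_i=\beta(U_i)$. Assumptions {\bf (C1)}, {\bf (C2)} and {\bf (C3)} are satisfied. Let $H$ be given by Theorem \ref{thm:comb}. The map $g=\exp\circ H\circ L$ coincides with $\varphi$ near $0$. It is thus a bounded quasiconformal embedding of $\DD$ into $\CC$.

By the measurable Riemann mapping theorem \cite[Chapter V]{Ahl}, there is a quasiconformal homeomorphism $\Phi$ of $\CC$ whose Beltrami coefficient is that of $g^{-1}$ on $g(\DD)$ and is zero elsewhere. Then $f=\Phi\circ g$ is holomorphic, injective and bounded.

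Let $\zeta\in\TT$ and $y=\beta(\zeta)$, and note that $\Phi\circ\exp$ is a homeomorphism of $\Cyl$ onto its image. Lemma \ref{lem:starlike} gives
$$I(f,\zeta)=\Phi(\exp I(y)).$$
The preimage under $L$ of the horizontal ray at height $y$ ends at $\zeta$. By Lindel\"of's theorem,
$$\Pi(f,\zeta)\subset\Phi(\exp\Pi(y)).$$
This inclusion is an equality when $\Pi(y)$ is a point. Otherwise $y\in V_3\cup V_4$, and equality follows from part (v) of Theorem \ref{thm:comb}, applied to the image of the radius. Parts (i) to (iv) of that theorem now give $U_i\subset U_i(f)$ for all $i$. Both families are partitions of $\TT$, so that $U_i=U_i(f)$.

\smallskip

For completeness, we recall why (i) holds. Diameters are taken in the spherical metric. The set $\{\zeta;\ \operatorname{diam}I(f,\zeta)<\varepsilon\}$ is open, which gives (a). Next,
$$E(f)=\bigcup_{i\ge1}\bigcap_{m\ge1}\big\{\zeta;\ \operatorname{diam}\{f(r\zeta);\ 1-1/m<r<1\}>1/i\big\},$$
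and the sets in this formula are open. With Theorem A, this gives (c).

Finally, let $\Delta$ range over a countable basis of open spherical discs, and let $\Delta'$ be the concentric closed disc of half the radius. The set $\{\zeta;\ I(f,\zeta)\cap\Delta'=\emptyset\}$ is open. The set of those $\zeta$ such that $f(r\zeta)\in\Delta$ for values of $r$ arbitrarily close to $1$ is a $G_\delta$ set. If the basis consists of all discs with rational radius and with centre in a countable dense set, then $\Pi(f,\zeta)=I(f,\zeta)$ exactly when $\zeta$ belongs to one of these two sets for every $\Delta$. Thus $U_1(f)\cup U_3(f)$ is a $G_\delta$ set, and it is dense by Theorem B. \qed

\section{Applications}\label{sec:applications}

\subsection{Radial limits and Taylor series}

\begin{proof}[Proof of Theorem \ref{thm:radial}]
Theorem \ref{thm:main} shows that (ii) implies (i). Conversely, let $E=\bigcup_iG_i$ have capacity zero, each $G_i$ being a $G_\delta$ set. Choose a maximal family of disjoint arcs $A_m$ such that, for each $m$, some $G_{i(m)}$ is dense in $A_m$. Let $O=\bigcup_mA_m$ and define
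$$U_3=\bigcup_m\big(A_m\cap G_{i(m)}\big),\qquad U_4=E\setminus U_3,\qquad U_1=\TT\setminus\Big(\overline O\cup\bigcup_i\overline{G_i}\Big).$$
Let $U_2$ be the rest of the circle. The sets $U_1$ and $U_3$ are $G_\delta$ sets, and $U_3$ is dense in $O$. By maximality, each $\overline{G_i}\setminus\overline O$ has empty interior. By Baire's theorem, $U_1$ is dense in $\TT\setminus\overline O$. Conditions (a), (b) and (c) hold, and we get a bounded univalent function $f$ with $E(f)=E$.

It remains to see that the Taylor series of a bounded univalent function $f(z)=\sum_kc_kz^k$ diverges exactly on $E(f)$. This is Fej\'er's Tauberian argument. The image has finite area, so that $\sum_kk|c_k|^2<+\infty$. If $1-\frac1n\le r\le1-\frac1{n+1}$, then
$$\Big|f(r\zeta)-\sum_{k\le n}c_k\zeta^k\Big|\le\frac1n\sum_{k\le n}k|c_k|+\sum_{k>n}|c_k|r^k.$$
Both terms tend to $0$ as $n\to+\infty$, by the Cauchy--Schwarz inequality.
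\end{proof}

\subsection{Prime ends up to a homeomorphism}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The conditions are invariant under homeomorphisms. They are necessary by Theorem \ref{thm:main}, since a set of capacity zero has measure zero. Conversely, assume that they hold and let $E=U_3\cup U_4$. By Theorem \ref{thm:main}, it suffices to find a homeomorphism $\chi$ such that $\chi^{-1}(E)$ has capacity zero.

The complement of $E$ is a Borel set which is uncountable in every arc. Hence every arc contains a Cantor set disjoint from $E$. Fix a dense $G_\delta$ set $Z$ of capacity zero, and write $\TT\setminus Z=\bigcup_mZ_m$, where $\emptyset=Z_0\subset Z_1\subset\cdots$ are closed and nowhere dense. We construct orientation preserving homeomorphisms $\chi_m$ with $\chi_m(Z_m)\cap E=\emptyset$, starting with the identity.

Given $\chi_m$, cut $\TT\setminus Z_m$ into a locally finite family of arcs $A$, with endpoints outside $Z_{m+1}$, such that $A$ and $\chi_m(A)$ have length less than $2^{-m}$. The compact set $Z_{m+1}\cap A$ lies in a Cantor subset of $A$. An increasing homeomorphism from $A$ onto $\chi_m(A)$ sends the latter onto a Cantor subset of $\chi_m(A)\setminus E$. Let $\chi_{m+1}$ be equal to these homeomorphisms on the arcs $A$, and to $\chi_m$ elsewhere.

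The maps $\chi_m$ and their inverses converge uniformly. The limit $\chi$ is a homeomorphism which agrees with $\chi_m$ on $Z_m$. Therefore $\chi^{-1}(E)\subset Z$.
\end{proof}

\subsection{An open question}

Theorem \ref{thm:main} decides where the cluster sets are degenerate and where they coincide. It does not prescribe their size, since the nested folds and the correction $\Phi$ both distort distances. A quantitative version would require a finer construction.

\begin{question}
Which pairs of functions on $\TT$ are of the form
$$\zeta\mapsto\big(\operatorname{diam}\Pi(f,\zeta),\ \operatorname{diam}I(f,\zeta)\big)$$
for some bounded univalent function $f$?
\end{question}

\end{document}
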